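\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Os}{\overline{\Omega^*}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Strict convexity and global regularity for GJE]{Strict $g$-convexity on arbitrary source domains and global $C^{1,\alpha}$ regularity for generated Jacobian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Caffarelli's interior and boundary $C^{1,\alpha}$ theorems to the second boundary value problem for generated Jacobian equations, under the exact analogues of his domain hypotheses. The generating function is $C^2$ and satisfies the Loeper maximum principle, the right-hand side lies between positive constants $\lambda$ and $\Lambda$, and the target is $g^*$-convex. On an arbitrary bounded open source, Aleksandrov solutions are strictly $g$-convex and locally $C^{1,\alpha}$. On a $g$-convex source they are $C^{1,\alpha}$ up to the boundary and generate a bi-H\"older homeomorphism of the closed domains. In both cases $\alpha=c_n\lambda/\Lambda$. Neither domain need be smooth, strictly convex, or contained in a larger domain on which the structure conditions hold. For a $g$-convex source and a $C^3$ generating function we also prove a global $W^{2,1+\epsilon}$ estimate.
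\end{abstract}

\maketitle

\section{Introduction}

Caffarelli's regularity theory for maps with convex potentials asks little of the domains. A convex target gives interior regularity, and a convex source and target give regularity up to the boundary. We show that the same is true for generated Jacobian equations (GJEs), Trudinger's common framework for optimal transport and geometric optics \cite{T14}.

We study the second boundary value problem
\begin{equation}\label{eq:gje}
\lambda\le|\det DY(\cdot,u,Du)|\le\Lambda\ \text{ in }\Omega,\qquad Y(\cdot,u,Du)(\Omega)=\Omega^*,
\end{equation}
where $0<\lambda\le\Lambda$ and $Y$ is determined by a generating function $g(x,y,z)$. The choice $g=x\cdot y-z$ gives the Monge--Amp\`ere equation, and $g=-c(x,y)-z$ gives optimal transport with cost $c$. Section \ref{sec:g} contains the definitions and the main results, Theorems \ref{thm:1} and \ref{thm:2}.

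For the Monge--Amp\`ere equation the interior and boundary theorems are in \cite{C1,C2}. For general costs one needs the weak form A3w of the Ma--Trudinger--Wang condition \cite{MTW}, whose synthetic version is Loeper's maximum principle \cite{L}. Under conditions of this kind, strict convexity and interior $C^{1,\alpha}$ regularity were obtained by Figalli, Kim, and McCann \cite{FKM}, V\'etois \cite{V}, Guillen and Kitagawa \cite{GK15}, and Chen and Wang \cite{CW}. These results involve strengthened convexity of the domains, structure conditions on larger domains, or a restriction on the dimension.

Less is known at the boundary. Trudinger and Wang \cite{TW} treat A3w with smooth densities and smooth uniformly convex domains. Boundary estimates for merely bounded densities have relied on the strict condition A3; see \cite{L,Liu} and the recent work of Hong and Wang \cite{HW}. The preprint \cite{O} gives bi-H\"older estimates under A3w for the squared distance on manifolds without boundary.

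For GJEs, Guillen and Kitagawa \cite{GK17} proved strict $g$-convexity and interior $C^{1,\alpha}$ regularity for $C^2$ generating functions satisfying a quantitative form of the maximum principle on larger domains. Rankin \cite[Theorem 1]{R} weakened their domain conditions. He assumes that $g\in C^3$, that the target is $g^*$-convex, and that $\Ob$ lies in a $g$-convex domain on which the structure conditions hold. At the end of \cite[\S6]{R} he raises the problem of doing without the larger domain when source and target are strictly convex. The global results of \cite{JT,R,T22} concern smooth data.

Theorem \ref{thm:1} removes the larger domain, puts no condition on the source in its place, and needs only $g\in C^2$. In particular it solves Rankin's problem. Theorem \ref{thm:2} carries the estimates to the boundary. To our knowledge both are new for optimal transport as well. We do not address higher regularity for smoother data.

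The proofs use neither $g$-cones nor Aleksandrov estimates. Suppose two points lie in one section of $u$. Up to a constant factor in the heights, the dual section at their midpoint is contained in the dual section at either point. The equation shows that the three dual sections have comparable volume. A subset occupying a fixed fraction of a convex set must reach well inside it, and this lets us reverse the inclusions. The result is an engulfing property which holds up to the boundary.

Sections \ref{sec:trans} and \ref{sec:seg} set up coordinates and derive quantitative consequences of the maximum principle. Engulfing is proved in Section \ref{sec:unif} and strict $g$-convexity in Section \ref{sec:strict}. The H\"older and Sobolev estimates follow in Sections \ref{sec:holder} and \ref{sec:sob}.

\section{Generating functions and $g$-convexity}\label{sec:g}

Let $\Omega$ and $\Omega^*\subset V$ be nonempty bounded open subsets of $\mathbf R^n$. The case $V=\Omega^*$ is allowed. The following are the conditions of \cite{R}, read on closed sets, with $C^2$ in place of $C^3$ and with $x$ confined to $\Ob$. A \emph{generating function} is a function $g$ satisfying A0, A1, A1$^*$ and A2.

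\smallskip
\textbf{A0.} The set $\Gamma\subset\Ob\times\overline V\times\mathbf R$ is compact and its fibres $I_{x,y}\subset\mathbf R$ are intervals. The function $g:\Gamma\to\mathbf R$ is the restriction of a $C^2$ function defined near $\Gamma$. There is a compact interval $J$ with $J\subset g(x,y,I_{x,y})$ for all $x\in\Ob$, $y\in\overline V$.

\textbf{A1.} For each $x$ the map $(y,z)\mapsto(g,g_x)(x,y,z)$ is injective.

\textbf{A1$^*$.} For each $(y,z)$ the map $x\mapsto (g_y/g_z)(x,y,z)$ is injective.

\textbf{A2.} On $\Gamma$ we have $g_z<0$ and $\det(g_{x_iy_j}-g_{x_iz}g_{y_j}/g_z)\ne0$.

\smallskip
Define $g^*$ by $g(x,y,g^*(x,y,s))=s$, and put
\[
p_{x,s}(y)=g_x(x,y,g^*(x,y,s)),\qquad q_{y,z}(x)=-\frac{g_y}{g_z}(x,y,z).
\]
A $g^*$-segment with respect to $x,s$ is a curve $\{y_t\}_{t\in[0,1]}\subset\overline V$ for which $p_{x,s}(y_t)$ is affine in $t$. As in \cite{R}, the maximum principle includes the requirement that the objects in it exist.

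\smallskip
\textbf{The Loeper maximum principle (LMP).} Let $x_0,x\in\Ob$, $s\in J$ and $y_0,y_1\in\Os$. Along the $g^*$-segment from $y_0$ to $y_1$ with respect to $x_0,s$, the function $f(t)=g(x,y_t,g^*(x_0,y_t,s))$ is defined and satisfies
\[
f(t)\le\max\{f(0),f(1)\}.
\]

\begin{definition}
A \emph{support} of $u:\Omega\to\mathbf R$ at $x_0$ is a function $g(\cdot,y_0,z_0):\Ob\to J$ which is at most $u$ in $\Omega$ and equals $u$ at $x_0$. The set of such $y_0$ is denoted $Yu(x_0)$. We call $u$ \emph{$g$-convex} if it has a support at each point, and \emph{strictly $g$-convex} if moreover each support touches $u$ only once.
\end{definition}

\begin{definition}
The set $\Omega^*$ is \emph{$g^*$-convex with respect to $u$} if $p_{x,u(x)}(\Omega^*)$ is convex for every $x\in\Omega$. The set $\Omega$ is \emph{$g$-convex with respect to $u$} if $q_{y,z}(\Omega)$ is convex for every support $g(\cdot,y,z)$.
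\end{definition}

\begin{definition}
A $g$-convex $u$ is an \emph{Aleksandrov solution} of \eqref{eq:gje} if $Yu(\Omega)\subset\Os$, $|\Omega^*\setminus Yu(\Omega)|=0$, and
\begin{equation}\label{eq:alek}
\lambda|A|\le|Yu(A)|\le\Lambda|A|\quad\text{for all Borel }A\subset\Omega.
\end{equation}
\end{definition}

By the \emph{data} we mean $g,\Gamma,J,\Omega,\Omega^*,\lambda,\Lambda$. The constants $c_n,C_n>0$ depend only on $n$.

\begin{theorem}\label{thm:1}
Let $g$ be a generating function satisfying LMP and $u$ an Aleksandrov solution of \eqref{eq:gje}. Suppose $\Omega^*$ is $g^*$-convex with respect to $u$. Then $u$ is strictly $g$-convex and $u\in C^{1,\alpha}_{\rm loc}(\Omega)$, where $\alpha=c_n\lambda/\Lambda$.

More precisely, let $K\subset\Omega$ be compact. There is $C$, depending only on the data and $K$, such that if $g_0$ is a support at $x_0\in K$ and $x\in\Omega$, then
\begin{gather}
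C^{-1}|x-x_0|^{1+1/\alpha}\le u(x)-g_0(x)\le C|x-x_0|^{1+\alpha},\label{eq:main1}\\
C^{-1}|x-x_0|^{1/\alpha}\le |Yu(x)-Yu(x_0)|\le C|x-x_0|^{\alpha}.\label{eq:main2}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm:2}
Suppose in addition that $\Omega$ is $g$-convex with respect to $u$.
\begin{enumerate}
\item The estimates \eqref{eq:main1} and \eqref{eq:main2} hold for all $x_0,x\in\Omega$, with $C$ depending only on the data. Hence $u\in C^{1,\alpha}(\Ob)$, and $Yu$ extends to a bi-H\"older homeomorphism of $\Ob$ onto $\Os$.
\item If $g$ is $C^3$, then $\|u\|_{W^{2,1+\epsilon}(\Omega)}\le C$, with $\epsilon>0$ and $C$ depending only on the data.
\end{enumerate}
\end{theorem}

For transport between densities bounded above and below, take $g=-c(x,y)-z$ and $V=\Omega^*$. All conditions on the cost are then imposed on $\Ob\times\Os$ only.

Neither the convexity of the target nor LMP can be omitted \cite{C1,MTW,L}. Nor can LMP be replaced in Theorem \ref{thm:1} by the pointwise condition A3w, as an example in Appendix \ref{sec:app} shows. Wang's examples \cite{W} show that $\alpha$ must tend to zero with $\lambda/\Lambda$. We do not claim that the linear rate is optimal.

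\section{Transformations}\label{sec:trans}

We prove the two theorems together. In the \emph{interior case} (Theorem \ref{thm:1}), $K$ is a compact subset of $\Omega$, which we enlarge when necessary. In the \emph{global case} (Theorem \ref{thm:2}), $K=\Ob$. Constants depend only on the data and $K$ unless we say otherwise.

\subsection*{Coordinates and sections}
Consider the maps sending $(x,y,z)$ to $(x,y,g)$, to $(x,g,g_x)$ and to $(g_y/g_z,y,z)$. Each is injective on the compact set $\Gamma$ and has invertible differential, so it is a $C^1$ diffeomorphism near $\Gamma$. Thus $p_{x,s}$ and $q_{y,z}$ are uniformly bi-Lipschitz, and their derivatives and inverse derivatives have a common modulus of continuity. In particular $|\partial\Omega^*|=0$, and $|\partial\Omega|=0$ in the global case.

As a supremum of supports, $u$ is Lipschitz and extends to $\Ob$. For $x\in\Ob$, $y\in\Os$ and $h\ge0$ define
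\begin{gather*}
v(y)=\max_{x'\in\Ob}g^*(x',y,u(x')),\qquad H(x,y)=u(x)-g(x,y,v(y)),\\
S_h(y)=\{x\in\Ob;\ H(x,y)\le h\},\qquad S^*_h(x)=\{y\in\Os;\ H(x,y)\le h\}.
\end{gather*}
For sets $A$ and $B$, we write $S_0^*(A)$ and $S_0(B)$ for the corresponding unions. Put $p_x=p_{x,u(x)}$ and $q_y=q_{y,v(y)}$.

When $y$ lies in the dense set $Yu(\Omega)$, its support is $g(\cdot,y,v(y))$. Hence $H$ is well defined, $S_0^*(x)=Yu(x)$ for $x\in\Omega$, and the following hold.
\begin{itemize}
\item[(S1)] For all $x,y$ we have $(x,y,v(y))\in\Gamma$, $g(x,y,v(y))\in J$ and $H(x,y)\ge0$. The sets $S_0(y)$ and $S_0^*(x)$ are nonempty.
\item[(S2)] $\lambda|A|\le|S_0^*(A)|$ and $|B|\le\Lambda|S_0(B)\cap\Omega|$ for compact $A\subset\Omega$ and $B\subset\Os$.
\item[(S3)] Each $P_x:=p_x(\Os)$ is convex. In the global case so is each $Q_y:=q_y(\Ob)$.
\end{itemize}
In the global case (S2) extends to compact $A\subset\Ob$. The sets $P_x,Q_y$ have bounded diameter and contain balls of a fixed radius. A \emph{segment with respect to $x$} (or $y$) is a curve which is affine in the coordinates $p_x$ (or $q_y$).

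Only (S1)--(S3) are used from now on. The pairs $(u,v)$ satisfying them form a class $\mathcal S$ which is compact under uniform convergence. Indeed (S1) gives uniform bounds and Lipschitz bounds, and (S1) and (S3) clearly pass to limits. So does (S2), because along a convergent sequence the sets $S_0^*(A)$ and $S_0(B)$ eventually lie in any neighbourhood of the corresponding compact sets for the limit.

\subsection*{Comparison functions}
The role of affine functions is played by
\begin{align*}
F_{x_0,x}(y)&=g(x,y,g^*(x_0,y,u(x_0)))-u(x),\\
F^*_{y_0,y}(x)&=g^*(x,y,g(x,y_0,v(y_0)))-v(y).
\end{align*}
The next lemma is a calculation, given in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:F}
There are functions $a,b$, bounded between positive constants, with $|a-1|\le C|x-x_0|$ and $b$ uniformly Lipschitz, such that
\begin{equation}\label{eq:FH}
F_{x_0,x}=aH(x_0,\cdot)-H(x,\cdot),\qquad F^*_{y_0,y}=b\,[H(\cdot,y_0)-H(\cdot,y)].
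\end{equation}
With $z=g^*(x_0,y,u(x_0))$ we have
\begin{equation}\label{eq:DF}
DF_{x_0,x}(y)=|g_z(x,y,z)|\,[q_{y,z}(x)-q_{y,z}(x_0)].
\end{equation}
The fields $DF_{x_0,x}/|x-x_0|$ and $DF^*_{y_0,y}/|y-y_0|$ have lengths between positive constants and a common modulus of continuity.
\end{lemma}

If $H(x_0,y_0)=H(x_1,y_1)=0$, then estimating $F_{x_0,x_1}(y_1)-F_{x_0,x_1}(y_0)$ gives
\begin{equation}\label{eq:mono}
H(x_0,y_1)+H(x_1,y_0)\le C|x_1-x_0|\,|y_1-y_0|.
\end{equation}

By LMP, $F_{x_0,x}$ is quasiconvex on $P_{x_0}$, that is, its sublevel sets are convex. The dual statement is familiar on convex domains (compare \cite{LT}). We need the fact that it persists across gaps in $\Omega$.

\begin{lemma}\label{lem:dual}
Let $\bar x\in\Omega$, or $\bar x\in\Ob$ in the global case. If $q_{y_0}(\bar x)$ is a convex combination of points $q_{y_0}(x_i)$ with $x_i\in\Ob$, then $F^*_{y_0,y}(\bar x)\le\max_iF^*_{y_0,y}(x_i)$ for every $y\in\Os$.
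\end{lemma}

\begin{proof}
Write $F^*=F^*_{y_0,y}$ and suppose $F^*(x_i)<F^*(\bar x)$ for all $i$. Then $y\ne y_0$. We may perturb the $x_i$ into $\Omega$ and move $\bar x$ so as to preserve the convex combination. This is possible because $q_{y_0}(\Omega)$ is open, or because $Q_{y_0}$ is convex.

Let $s=g(\bar x,y_0,v(y_0))$, and let $y_t$ be the $g^*$-segment from $y_0$ to $y$ with respect to $\bar x,s$. For $f(t)=g(x,y_t,g^*(\bar x,y_t,s))$, the inequality $F^*(x)<F^*(\bar x)$ is equivalent to $f(1)<f(0)$. By LMP it implies $f'(0)\le0$, that is,
\[
[q_{y_0}(x)-q_{y_0}(\bar x)]\cdot\dot y_0\le0.
\]
This holds for all $x$ near each $x_i$, and $\dot y_0\neq0$. So it is strict at each $x_i$, and taking the convex combination gives $0<0$.
\end{proof}

\section{Estimates along segments}\label{sec:seg}

A quasiconvex function with nonvanishing gradient is almost convex on short segments. The argument is in the spirit of Jeong \cite{J}, who derived the quantitative quasiconvexity of \cite{GK15} from Loeper's condition.

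\begin{lemma}\label{lem:almost}
Let $P$ be compact and convex, with diameter at most $R$ and $B_\rho(p_*)\subset P$. Let $F\in C^1(P)$ be quasiconvex. Suppose $|DF|\ge1$ and $DF$ has modulus of continuity $\omega$. For each $\epsilon>0$ there is $r=r(\epsilon,\rho,R,\omega)>0$ such that, if $p_0,p_1\in P$ and $|p_1-p_0|\le r$, then for $t\in[0,1]$ and $p_t=(1-t)p_0+tp_1$,
\[
F(p_t)\le(1-t)F(p_0)+tF(p_1)+\epsilon|F(p_1)-F(p_0)|.
\]
\end{lemma}

\begin{proof}
We may assume $\Delta:=F(p_1)-F(p_0)\ge0$. Choose $e$ with $|p_0+e-p_*|\le\rho/2$ such that $m:=DF(p_0)\cdot e$ satisfies $|m|\ge\frac\rho2|DF(p_0)|$. For small $r$ we have $p_t+se\in P$ for all $s,t\in[0,1]$, and $\Delta/|m|\le4r/\rho$. Given $\delta\in(0,1/2)$, decrease $r$ so that $|D_eF-m|\le\delta|m|$ at all these points with $s\le8r/\rho$.

If $m>0$, take $s=\Delta/((1+\delta)m)$. Then $F(p_0+se)\le F(p_1)$, and quasiconvexity gives $F(p_t+(1-t)se)\le F(p_1)$. Hence
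\[
F(p_t)\le F(p_1)-(1-t)\tfrac{1-\delta}{1+\delta}\Delta.
\]
If $m<0$, take $s=\Delta/((1-\delta)|m|)$. Then $F(p_1+se)\le F(p_0)$, so $F(p_t+tse)\le F(p_0)$. Hence
\[
F(p_t)\le F(p_0)+t\tfrac{1+\delta}{1-\delta}\Delta.
\]
In either case it suffices to take $\delta\le\epsilon/4$.
\end{proof}

After multiplication by a constant, Lemma \ref{lem:almost} applies uniformly to $F_{x_0,x}$ on $P_{x_0}$. By Lemma \ref{lem:dual} it also applies to $F^*_{y_0,y}$. Here the convex set is $Q_{y_0}$ in the global case, and a ball of fixed radius about any point of $q_{y_0}(K)$ in the interior case. If $x=x_0$ or $y=y_0$, the function vanishes and the conclusion is trivial.

\begin{lemma}\label{lem:seg}
There is $M\ge1$ with the following properties for all $h\ge0$.
\begin{enumerate}
\item The convex hull of $S_h^*(x_0)$ in the coordinates $p_{x_0}$ lies in $S^*_{Mh}(x_0)$.
\item Let $y_t$ be a segment with respect to $x_0$ with endpoints in $S_h^*(x_0)$. For $0\le t<1$,
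\begin{align}
H(x_0,y_t)&\le M\sqrt t\,h&&\text{if }H(x_0,y_0)=0,\label{eq:sqrt}\\
H(x,y_0)&\le M(1-t)^{-2}[H(x,y_t)+h]&&\text{for all }x\in\Ob.\label{eq:harnack}
\end{align}
\item Every point of $\Omega$ (of $\Ob$ in the global case) in the convex hull of $S_h(y_0)$, taken in the coordinates $q_{y_0}$, lies in $S_{Mh}(y_0)$.
\item Let $x_t$ be a segment with respect to $y_0$ which lies in $K$ and has endpoints in $S_h(y_0)$. Then
\begin{equation}\label{eq:dualharnack}
H(x_0,y)\le M[H(x_{1/2},y)+h]\quad\text{for all }y\in\Os.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar a=\sup a$. By \eqref{eq:FH} and quasiconvexity, $F_{x_0,x}\le\bar ah$ on the convex hull in (1), for every $x$. Given $y$ in that hull, take $x\in S_0(y)$. Then $F_{x_0,x}(y)=aH(x_0,y)$, which proves (1).

For (2) put $f(t)=F_{x_0,x}(y_t)$. Lemma \ref{lem:almost} with $\epsilon=1/6$ provides an integer $k\ge1$ such that
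\begin{equation}\label{eq:mid}
f(\tfrac{s+t}2)\le\tfrac23\max\{f(s),f(t)\}+\tfrac13\min\{f(s),f(t)\}\quad\text{if }|s-t|\le1/k.
\end{equation}
If $H(x_0,y_0)=0$ then $f(0)\le0$, so by induction $f\le(2/3)^j\bar ah$ on $[0,2^{-j}/k]$. Thus $f(t)\le\sqrt{2kt}\,\bar ah$, and choosing $x\in S_0(y_t)$ gives \eqref{eq:sqrt}.

For arbitrary $x$, the function $\phi=\bar ah-f$ is nonnegative and quasiconcave. By \eqref{eq:mid}, $\phi(\frac{s+t}2)\ge\phi(s)/3$ when $|s-t|\le1/k$. Take $2k-2$ steps of length $1/(2k)$ from $0$, and then halve the distance to $1$ a further $j$ times. This gives $\phi(1-2^{-j}/k)\ge3^{-j}9^{1-k}\phi(0)$. By quasiconcavity,
\begin{equation}\label{eq:phi}
\phi(t)\ge9^{-k}(1-t)^2\phi(0).
\end{equation}
Since $\phi(0)\ge H(x,y_0)$ and $\phi(t)\le\bar ah+H(x,y_t)$, we obtain \eqref{eq:harnack}.

The same arguments applied to $F^*_{y_0,y}$, with Lemma \ref{lem:dual} supplying quasiconvexity, prove (3) and (4).
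\end{proof}

\section{Uniform estimates}\label{sec:unif}

Let $x\in\Ob$, $h>0$ and $L\ge1$. In the coordinates $p_x$, contract $S^*_{Lh}(x)$ towards a point of $S_0^*(x)$ by the factor $(ML)^{-2}$. By \eqref{eq:sqrt} the image lies in $S_h^*(x)$, so
\begin{equation}\label{eq:doubling}
0<|S^*_{Lh}(x)|\le CL^{2n}|S_h^*(x)|.
\end{equation}
The equation enters through the next lemma. For the quadratic cost, comparisons between the masses of primal and dual sections are well known; see for instance \cite{CT}.

\begin{lemma}\label{lem:vol}
Let $x_0\in K$, $x\in\Ob$ and $h>0$. If $S_h^*(x_0)$ and $S_h^*(x)$ intersect, then
\[
|S_h^*(x)|\le C\frac\Lambda\lambda|S_h^*(x_0)|.
\]
\end{lemma}

\begin{proof}
Let $y_0$ be a common point and put $S=S_{4Mh}(y_0)$. Let $B$ be the contraction of $S_h^*(x)$ towards $y_0$ by the factor $1/2$, in the coordinates $p_x$. By \eqref{eq:harnack}, $S_0(B)\subset S$. Therefore (S2) gives
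\[
|S_h^*(x)|\le C|B|\le C\Lambda|S|.
\]

Next let $S^t$ be the contraction of $S$ towards $x_0\in S$ by the factor $t$, in the coordinates $q_{y_0}$. In the global case put $\theta=1$. In the interior case choose $\theta\in(0,1]$, depending only on the data and $K$, so that the sets $S^t$ with $t\le\theta$ are defined and lie in a fixed compact subset of $\Omega$. We take $M$ to be the constant for this larger compact set.

By Lemma \ref{lem:seg}(3), $S^\theta\subset S_{4M^2h}(y_0)$. Each point of $S^{\theta/2}$ is the midpoint of a segment from $x_0$ to $S^\theta$. So \eqref{eq:dualharnack} gives $S_0^*(S^{\theta/2})\subset S^*_{4M^3h}(x_0)$, and by (S2)
\[
\lambda\theta^n|S|\le C\lambda|S^{\theta/2}|\le C|S^*_{4M^3h}(x_0)|.
\]
Combine the two estimates with \eqref{eq:doubling}.
\end{proof}

\begin{lemma}\label{lem:reverse}
For each $L\ge1$ there is $L'$ such that, for $x_0\in K$, $x\in\Ob$ and $h>0$,
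\[
S_h^*(x_0)\subset S^*_{Lh}(x)\quad\text{implies}\quad S^*_{Lh}(x)\subset S^*_{L'h}(x_0).
\]
\end{lemma}

\begin{proof}
Work in the coordinates $p_x$. The convex hull $P$ of $S^*_{Lh}(x)$ lies in $S^*_{MLh}(x)$. By Lemma \ref{lem:vol} at height $MLh$ and \eqref{eq:doubling}, its subset $S_h^*(x_0)$ has measure at least $\eta|P|$, where $\eta=cL^{-2n}\lambda/\Lambda\in(0,1]$.

Let $y_0\in S^*_{Lh}(x)$ and $t=1-\eta/(2n)$. The contraction of $P$ towards $y_0$ by the factor $t$ lies in $P$ and has measure at least $(1-\eta/2)|P|$. It therefore meets $S_h^*(x_0)$. So there is a segment in $P$ starting at $y_0$ with $H(x_0,y_t)\le h$. Now \eqref{eq:harnack}, with $x$ and $x_0$ interchanged, yields
\begin{equation}\label{eq:last}
H(x_0,y_0)\le M(1-t)^{-2}(1+ML)h.\qedhere
\end{equation}
\end{proof}

\begin{theorem}[Engulfing]\label{thm:engulf}
There is $N\ge1$ such that, whenever $y,y'\in\Os$ and $x,x'$ are joined in $K$ by a segment with respect to $y$,
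\begin{equation}\label{eq:engulf}
H(x',y')\le N\max\{H(x',y),\,H(x,y),\,H(x,y')\}.
\end{equation}
In the global case this holds for all $x,x'\in\Ob$ and $y,y'\in\Os$.
\end{theorem}

\begin{proof}
Let $h$ be any number larger than the maximum, and let $\bar x$ be the midpoint of the segment. Applying \eqref{eq:dualharnack} from each end,
\[
\max\{H(x,\cdot),H(x',\cdot)\}\le M[H(\bar x,\cdot)+h].
\]
In particular $S_h^*(\bar x)\subset S^*_{2Mh}(x)$. The latter set contains $y'$, so Lemma \ref{lem:reverse} gives $H(\bar x,y')\le L'h$. Hence $H(x',y')\le M(L'+1)h$.
\end{proof}

\section{Strict convexity without a containing domain}\label{sec:strict}

Call $e$ \emph{inward} at $y_0\in\Os$ if it lies in the interior of the tangent cone to $\Os$ at $y_0$. Tangent cones are preserved by $C^1$ diffeomorphisms. So for any $x$, this says that $\bar e=Dp_x(y_0)e$ points from $p_x(y_0)$ into the interior of the convex set $P_x$. Thus inward vectors form a nonempty open set. For small $t\geq 0$ we have $y_0+te\in\Os$, and $p+t\bar e\in P_x$ for all $p\in P_x$ near $p_x(y_0)$. Inward vectors for $\Ob$ at points of $K$ are defined in the same way.

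\begin{theorem}\label{thm:strict}
If $x_0\in K$ and $H(x_0,y_0)=0$, then $S_0(y_0)=\{x_0\}$.
\end{theorem}

\begin{proof}
Write $G=S_0(y_0)$ and $q=q_{y_0}$, and suppose $G\neq\{x_0\}$. In this proof constants may depend on the points chosen.

\emph{Step 1. Three collinear points of $G$.}
Suppose $x\in G\cap\Omega$ (or $x\in G$ in the global case) and $x'\in G$. An initial piece of the line segment from $q(x)$ to $q(x')$ lies in $q(\Omega)$ (respectively $Q_{y_0}$). By Lemma \ref{lem:seg}(3) it lies in $q(G)$. Fix one such nontrivial piece $I$ starting at $q(x_0)$, and an inward vector $e$ at $y_0$ which is not orthogonal to $I$.

Take $t_k\downarrow0$, $y_k=y_0+t_ke$ and $x_k\in S_0(y_k)$. Along a subsequence $x_k\to x_+\in G$. By \eqref{eq:mono},
\begin{equation}\label{eq:flat}
H(x_+,y_k)=o(t_k).
\end{equation}
For $x,x'\in G$, Lemma \ref{lem:F} shows that $F_{x,x'}(y_0)=0$ and that $DF_{x,x'}(y_0)$ is a positive multiple of $q(x')-q(x)$. Since $F_{x_+,x}(y_k)\le CH(x_+,y_k)$, it follows from \eqref{eq:flat} that $x_+$ maximises $q\cdot e$ on $G$.

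We can therefore choose $x_-$ with $q(x_-)\in I$ and $q(x_-)\cdot e<q(x_+)\cdot e$. Then choose $\bar x\in G$ with $q(\bar x)$ strictly between $q(x_-)$ and $q(x_+)$. In the interior case we take $\bar x\in\Omega$ and enlarge $K$ to contain it. Put $F_\pm=F_{\bar x,x_\pm}$. These functions vanish at $y_0$, their gradients there point in opposite directions, and $D_eF_+(y_0)>0$. In particular, for large $k$,
\begin{equation}\label{eq:steep}
H(\bar x,y_k)\ge cF_+(y_k)\ge ct_k.
\end{equation}

\emph{Step 2. We show $H(x_+,\cdot)\le LH(\bar x,\cdot)$ for some $L\ge1$.}
Work on $P_{\bar x}$, translated so that $y_0$ is the origin, and let $\bar e$ correspond to $e$. Near the origin $D_{\bar e}F_-\le-c$. By quasiconvexity,
\begin{equation}\label{eq:sign}
F_\pm(p)\le0\quad\text{implies}\quad DF_\pm(0)\cdot p\le0.
\end{equation}
Let $p$ be near the origin, and let $h>H(\bar x,p)$ be small. Since $F_-(p)\le Ch$, we have $F_-(p+C_1h\bar e)\le0$ for a constant $C_1$. The gradients at the origin are opposite, so \eqref{eq:sign} gives $DF_+(0)\cdot(p+C_1h\bar e)\ge0$. Thus
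\[
DF_+(0)\cdot(p+(C_1+1)h\bar e)>0,
\]
and \eqref{eq:sign} now gives $F_+(p+(C_1+1)h\bar e)>0$. It follows that $F_+(p)\ge-Ch$, and so $H(x_+,p)\le Ch$ by \eqref{eq:FH}. This proves the claim near the origin.

Now fix $\tau\in(0,1)$ so small that the claim holds on $\tau P_{\bar x}$. For any $p\in P_{\bar x}$, apply \eqref{eq:harnack} and Lemma \ref{lem:seg}(1) to the segment from $p$ to $0$. We obtain
\[
H(x_+,p)\le M\tau^{-2}[H(x_+,\tau p)+H(\bar x,p)]\le LH(\bar x,p).
\]

\emph{Step 3. Conclusion.}
By Step 2, $S_h^*(\bar x)\subset S^*_{Lh}(x_+)$ for all $h>0$. Lemma \ref{lem:reverse} gives $H(\bar x,\cdot)\le CH(x_+,\cdot)$, which contradicts \eqref{eq:flat} and \eqref{eq:steep}.
\end{proof}

\section{$C^{1,\alpha}$ regularity}\label{sec:holder}

\begin{lemma}\label{lem:local}
For $x_0\in K$ the set $S_0^*(x_0)$ consists of a single point $y_0=Tx_0$. For each $\rho>0$ there is $h_0>0$, depending only on $\rho$, the data and $K$, such that
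\[
S_{h_0}(y_0)\subset B_\rho(x_0),\qquad S^*_{h_0}(x_0)\subset B_\rho(y_0).
\]
\end{lemma}

\begin{proof}
Suppose $y\ne y'$ lie in $S_0^*(x_0)$. Choose $e$ inward at $x_0$ with $D_eF^*_{y,y'}(x_0)\ne0$. Take $x_k=x_0+t_ke$ with $t_k\downarrow0$, and $y_k\in S_0^*(x_k)$. We may assume $y_k\to\bar y\in S_0^*(x_0)$. By \eqref{eq:mono}, $H(x_k,\bar y)=o(t_k)$. By \eqref{eq:engulf}, both $H(x_k,y)$ and $H(x_k,y')$ are at most $NH(x_k,\bar y)$. Hence $F^*_{y,y'}(x_k)=o(t_k)$, contrary to the choice of $e$.

If the second assertion failed, compactness of $\mathcal S$ and $K$ would give a member of $\mathcal S$ violating either the first assertion or Theorem \ref{thm:strict}.
\end{proof}

Since small sections have small diameter, the engulfing constant at small scales does not depend on $g$ or the domains.

\begin{lemma}\label{lem:univ}
There is $r>0$ such that, for $x_0\in K$ and $y_0=Tx_0$, inequality \eqref{eq:engulf} holds with $N=C_n\Lambda/\lambda\geq 1$ for all $x,x'\in\Ob\cap B_r(x_0)$ and $y,y'\in\Os\cap B_r(y_0)$.
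\end{lemma}

\begin{proof}
We follow the constants through the proof of Theorem \ref{thm:engulf}, where now we may take $h\le Cr$. Every section used has height at most $Ch$. Fix $\rho>0$. By Lemma \ref{lem:local} and the Lipschitz continuity of $H$, if $r$ is small then the following all lie in $B_\rho(x_0)$ or $B_\rho(y_0)$: these sections, their convex hulls, and the sets $S_0(\cdot)$, $S_0^*(\cdot)$ of points in the hulls. Lemma \ref{lem:seg} is applied only to such points.

For small $\rho$ we have $1/2\le a\le2$ there, while $b$ and the Jacobian of each coordinate map vary by a factor of at most $2$. We may also take $k=1$ in \eqref{eq:mid} and $\theta=1$ in Lemma \ref{lem:vol}. Then $M$ is an absolute constant, and the constants $C$ in \eqref{eq:doubling} and Lemma \ref{lem:vol} depend only on $n$. Lemma \ref{lem:reverse} is used with $L=2M$, so in its proof $1-t=c_n\lambda/\Lambda$.

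Finally, decrease $\rho$ so that Lemma \ref{lem:almost} applies to the whole segment in that proof with $\epsilon=(1-t)/2$. Together with quasiconcavity, this improves \eqref{eq:phi} to $\phi(t)\ge\frac12(1-t)\phi(0)$ for our value of $t$. So $(1-t)^{-2}$ may be replaced by $(1-t)^{-1}$ in \eqref{eq:last}, and $L',N\le C_n\Lambda/\lambda$.
\end{proof}

Passing from engulfing to H\"older estimates is an idea of Forzani and Maldonado \cite{FM}, also used in \cite{FKM,GK17}. The version below uses only inward segments, so it applies at the boundary.

\begin{proof}[Proof of Theorem \ref{thm:1} and Theorem \ref{thm:2}(1)]
Take $N,r$ from Lemma \ref{lem:univ} and put $\alpha=1/(4N)$, so that $2^{1+\alpha}<2+1/N$. Let $x_0\in K$ and $y_0=Tx_0$.

\emph{Step 1. Decay along segments.}
Let $y_t$ be a short segment with respect to $x_0$ starting at $y_0$. Put $\zeta(t)=H(x_0,y_t)$ and take $x\in S_0(y_{1/2})$. By Lemma \ref{lem:local}, $x$ is close to $x_0$, so \eqref{eq:engulf} gives $\zeta(1/2)\le NH(x,y_0)$. Given $\epsilon\in(0,1/2)$, if the segment is short enough then $F=F_{x_0,x}$ satisfies
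\[
F(y_0)\le-\frac{\zeta(1/2)}N,\qquad F(y_{1/2})\ge(1-\epsilon)\zeta(1/2),\qquad F(y_1)\le(1+\epsilon)\zeta(1).
\]
The expression $\frac12(s+s')+\epsilon|s-s'|$ increases in both $s$ and $s'$. Hence Lemma \ref{lem:almost} gives
\[
\Big(1-\epsilon+\frac{1-2\epsilon}{2N}\Big)\zeta(1/2)\le\Big(\frac12+\epsilon\Big)(1+\epsilon)\zeta(1).
\]
For $\epsilon$ small in terms of $N$, this implies $\zeta(1/2)\le2^{-1-\alpha}\zeta(1)$. Iterate, and use Lemma \ref{lem:seg}(1) between dyadic points. For every segment with respect to $x_0$ starting at $y_0$, of any length, we obtain
\begin{equation}\label{eq:decay}
H(x_0,y_t)\le Ct^{1+\alpha}.
\end{equation}

\emph{Step 2. Lower bounds.}
Let $x\in\Ob\cap B_r(x_0)$ and $F=F_{x_0,x}$. The set $P_{x_0}$ contains a ball of fixed radius. So by Lemma \ref{lem:F} there are a constant $\tau>0$ and a segment $y_t$ from $y_0$ such that $y_t\in B_r(y_0)$ and $|\frac d{dt}F(y_t)|\ge c|x-x_0|$ for $t\le\tau$. For these $t$, \eqref{eq:engulf} gives $H(x,y_t)\le N\max\{H(x,y_0),H(x_0,y_t)\}$. By \eqref{eq:FH} and \eqref{eq:decay},
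\[
c|x-x_0|t\le|F(y_t)-F(y_0)|\le C[H(x,y_0)+t^{1+\alpha}].
\]
Taking $t$ to be a small multiple of $|x-x_0|^{1/\alpha}$ gives the first of the inequalities
\begin{equation}\label{eq:lower}
H(x,y_0)\ge c|x-x_0|^{1+1/\alpha},\qquad H(x_0,y)\ge c|y-y_0|^{1+1/\alpha}.
\end{equation}
The second follows by repeating Steps 1 and 2 with the variables exchanged. Indeed \eqref{eq:engulf} is symmetric under this exchange. We use $F^*_{y_0,y}/b(x_0)$ in place of $F$. In place of $P_{x_0}$ we use $Q_{y_0}$ in the global case, and a ball of fixed radius about $q_{y_0}(x_0)$ in the interior case. By Lemma \ref{lem:local}, after decreasing $c$, \eqref{eq:lower} holds for all $x\in\Ob$ and $y\in\Os$.

\emph{Step 3. Conclusion.}
If $H(x,y)=0$, then \eqref{eq:mono} and \eqref{eq:lower} give
\[
|x-x_0|^{1+1/\alpha}+|y-y_0|^{1+1/\alpha}\le C|x-x_0|\,|y-y_0|.
\]
This proves \eqref{eq:main2}. The lower bound in \eqref{eq:main1} is \eqref{eq:lower}, and the upper bound follows from \eqref{eq:mono} and \eqref{eq:main2}. Consequently $u$ is differentiable, and $Du(x)=g_x(x,Tx,v(Tx))$ is $C^\alpha$ on $K$. In the global case $T$ maps $\Ob$ onto $\Os$ by (S1).
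\end{proof}

\begin{remark}
In Theorem \ref{thm:2}(1) the densities may vanish at the boundary, as in \cite{JS} for the quadratic cost. Let $\mu=\operatorname{dist}(x,\partial\Omega)^{\beta}dx$ and $\nu=\operatorname{dist}(y,\partial\Omega^*)^{\gamma}dy$ with $\beta,\gamma\ge0$. Replace \eqref{eq:alek} by $\lambda\mu(A)\le\nu(Yu(A))\le\Lambda\mu(A)$. In the coordinates $p_x$, the measure $\nu$ is comparable to $\operatorname{dist}(p,\partial P_x)^\gamma dp$. The distance function is concave, so contracting by $t$ towards a point of $P_x$ multiplies this measure by at least $t^{n+\gamma}$. The same applies to $\mu$, and this is all that Section \ref{sec:unif} requires. Using Theorem \ref{thm:engulf} in place of Lemma \ref{lem:univ}, we obtain Theorem \ref{thm:2}(1) with $\alpha,C$ depending on the data and $\beta,\gamma$.
\end{remark}

\section{Global Sobolev regularity}\label{sec:sob}

In this section we are in the global case and $g\in C^3$. We adapt the scheme of De Philippis, Figalli, and Savin \cite{DFS} and Schmidt \cite{S}. Interior estimates for general costs are in \cite{DF}, and global estimates for the quadratic cost are in \cite{SY}.

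By (S2), the homeomorphism $T$ changes measure by bounded factors. Put $\Sigma_h(x)=S_h(Tx)$. With $N$ from Theorem \ref{thm:engulf},
\begin{equation}\label{eq:T}
T(\Sigma_h(x))\subset S^*_{Nh}(x),\qquad T^{-1}(S_h^*(x))\subset\Sigma_{Nh}(x).
\end{equation}
So by \eqref{eq:doubling} the volumes of $\Sigma_h(x)$, $\Sigma_{2h}(x)$ and $S_h^*(x)$ are comparable. Also by \eqref{eq:engulf}, if $\Sigma_{h'}(x')$ meets $\Sigma_h(x)$ and $h'\le2h$, then $\Sigma_{h'}(x')\subset\Sigma_{2Nh}(x)$. Vitali's argument therefore applies. Any family of these sections with bounded heights has a countable disjoint subfamily which covers the union once its heights are multiplied by $2N$.

Both $u$ and $v$ are semiconvex, being suprema of uniformly $C^2$ functions. Say $D^2u\ge-C_0I$. The measure $\sigma=\Delta u+nC_0+1$ on $\Omega$ satisfies $|D^2u|\le C\sigma$. We extend it by zero to $\Ob$. Let $w\ge1$ be the density of its absolutely continuous part, and put
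\[
m(x,h)=\sigma(\Sigma_h(x))/|\Sigma_h(x)|.
\]

\begin{lemma}\label{lem:sob}
There are $L\geq 1$ and $c,C>0$ such that, for all $x_0\in\Ob$ and $h>0$, we have $m(x_0,h)\le C(1+1/h)$ and
\[
|\{w\ge c\,m(x_0,h)\}\cap\Sigma_{Lh}(x_0)|\ge c|\Sigma_h(x_0)|.
\]
\end{lemma}

\begin{proof}
Let $y_0=Tx_0$. Let $P$ be the convex hull of $p_{x_0}(S^*_{2MNh}(x_0))$ and $R\le C$ its diameter.

\emph{Step 1. We show $m(x_0,h)\le C(1+R^2/h)$.}
The convex hull $Q$ of $q_{y_0}(\Sigma_{2h}(x_0))$ lies in $q_{y_0}(\Sigma_{2Mh}(x_0))$. For $x\in\Sigma_{2Mh}(x_0)$, \eqref{eq:T} gives
\[
|D_xH(x,y_0)|\le C|Tx-y_0|\le CR.
\]
Following segments from $x_0$, we see that $Q$ contains $Q_{y_0}\cap B_{ch/R}(q_{y_0}(x_0))$. It thus contains a ball of radius $\rho=c\min\{1,h/R\}$, and convexity gives $\mathcal H^{n-1}(\partial Q)\le n|Q|/\rho$.

The open set $O=q_{y_0}^{-1}(\operatorname{int}Q)\subset\Omega$ contains $\Sigma_h(x_0)\cap\Omega$. Test $\Delta_xH(\cdot,y_0)$ against cutoffs of $\operatorname{dist}(q_{y_0}(\cdot),\partial Q)$ which increase to $1$ in $O$. This yields
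\[
\sigma(O)\le CR\,\mathcal H^{n-1}(\partial Q)+C|Q|\le C(1+R^2/h)|\Sigma_h(x_0)|.
\]

\emph{Step 2. A pointwise inequality.}
Work in the coordinates $p_{x_0}$, which are now $C^2$. For $x\in\Ob$ let $\psi^x=v-g^*(x,\cdot,u(x))$. This function is semiconvex and comparable to $H(x,\cdot)$. In particular $\psi:=\psi^{x_0}$ satisfies $0\le\psi\le Ch$ on $P$.

Let $e$ be the unit direction of a diameter of $P$. Let $P'$ be the contraction of $P$ by $1/2$ towards the midpoint of this diameter. Then $P'+se\subset P$ for $|s|\le R/4$. We claim that for $|s|\le R/8$ and almost every $y\in P'+se$,
\begin{equation}\label{eq:point}
\frac c{w(T^{-1}y)}\le\psi_{ee}(y)+\frac{Ch}R.
\end{equation}
By Aleksandrov's theorem we may assume that $x=T^{-1}y\in\Omega\setminus\{x_0\}$, that $u$ is twice differentiable at $x$ with $|D^2u(x)|\le Cw(x)$, and that $v$ is twice differentiable at $y$. With $F=F_{x_0,x}$ we have
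\[
\psi=\psi^x+\beta F,
\]
where $1/\beta$ is the mean of $|g_z(x,\cdot,z)|$ over $z$ between $g^*(x_0,\cdot,u(x_0))$ and $g^*(x,\cdot,u(x))$. Thus $\|\beta\|_{C^2}\le C$.

Consider $\psi^x$ first. Let $\xi$ be the vector in the original coordinates corresponding to $e$ at $y$. For small $t>0$ and a constant $\kappa>0$, define $x'$ by $q_y(x')-q_y(x)=\kappa t\xi/w(x)$. Then $F_{x,x'}(y)=-H(x',y)\ge-C\kappa^2t^2/w(x)$. By Lemma \ref{lem:F}, for small $t$,
\[
C\psi^x(y+te)\ge F_{x,x'}(y+te)\ge(c\kappa-C\kappa^2)t^2/w(x).
\]
Fix $\kappa$ small. Since $\psi^x$ attains its minimum $0$ at $y$, we get $\psi^x_{ee}(y)\ge c/w(x)$.

Now consider $F$. Differentiating \eqref{eq:DF} gives $|D^2F|\le C|x-x_0|\le C|DF|$. By quasiconvexity, $D^2F$ is nonnegative on vectors orthogonal to $DF$. Splitting $e$ into its parts along and orthogonal to $DF$, we find
\[
F_{ee}\ge-C|F_e|.
\]
If $F_e(y)>0$, it follows that $F_e(y+te)\ge cF_e(y)$ for $0\le t\le R/8$. But $F(y)\ge0$, and $F\le Ch$ on $P$. So $F_e(y)\le Ch/R$. The same argument with $-e$ gives $|F_e(y)|\le Ch/R$. Therefore at $y$
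\[
(\beta F)_{ee}\ge-C(|F_e|+|F|)\ge-Ch/R,
\]
which proves \eqref{eq:point}.

\emph{Step 3. Averaging.}
Fix a nonzero $\chi\in C_c^\infty(-1/8,1/8)$ with $\chi\ge0$. The singular part of the second derivative of a semiconvex function is nonnegative. So for almost every $p\in P'$,
\[
\int\chi(s/R)\psi_{ee}(p+se)\,ds\le R^{-2}\int\chi''(s/R)\psi(p+se)\,ds\le Ch/R.
\]
Integrate over $P'$ and use \eqref{eq:point}. For some $s$, the mean of $1/(w\circ T^{-1})$ over $P'+se$ is at most $Ch/R^2$. Hence $w\circ T^{-1}\ge cR^2/h$ on at least half of that set. By Step 1 and $w\ge1$, we have $w\circ T^{-1}\ge c\,m(x_0,h)$ there. Pulling back by \eqref{eq:T} proves the lemma with $L=2M^2N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
For a constant $h_1$ we have $\Sigma_{h_1}(x)=\Ob$ for all $x$. So $t_0:=\sigma(\Omega)/|\Omega|\le C$. Let $t>t_0$. For each $x$ with $\sup_hm(x,h)>t$, choose $h_x\le h_1$ such that
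\[
m(x,h_x)>t\ge m(x,h)\quad\text{for all }h\ge2h_x.
\]
Select disjoint sections $\Sigma_{Lh_i}(x_i)$, with $h_i=h_{x_i}$, such that $O_t=\bigcup_i\Sigma_{2NLh_i}(x_i)$ contains all these $x$. By doubling and Lemma \ref{lem:sob},
\[
\sigma(O_t)\le t\sum_i|\Sigma_{2NLh_i}(x_i)|\le Ct\,|\{w>ct\}|.
\]
Outside $O_t$ we have $m(x,h)\le t$ for all $h$. Cover a compact set $Z\subset\Omega\setminus O_t$ by the sections $\Sigma_h(x)$, $x\in Z$, apply Vitali's argument, and let $h\to0$. This gives $\sigma(Z)\le C_1t|Z|$.

Write $\sigma_s$ for the singular part of $\sigma$, and $I(t)=\int_{\{w>t\}}w$. We have shown
\[
\sigma_s(\Omega)+I(C_1t)\le Ct\,|\{w>ct\}|.
\]
Since $w\in L^1$, the right side tends to zero as $t\to\infty$, so $\sigma_s=0$. For a large constant $\Theta\geq C_1$, the same inequality gives
\[
I(\Theta t)\le\frac Cc[I(ct)-I(\Theta t)]+\frac C\Theta I(\Theta t).
\]
Taking $\Theta\geq 2C$, we obtain $I(\Theta t)\le\vartheta I(ct)$ with $\vartheta<1$. Iteration yields $I(t)\le Ct^{-2\epsilon}$ for some $\epsilon>0$. Hence $\int_\Omega w^{1+\epsilon}\le C$.
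\end{proof}

\appendix
\section{Omitted proofs}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:F}]
The function $s\mapsto g(x,y,g^*(x_0,y,s))$ on $J$ has derivative $g_z(x,y,z)/g_z(x_0,y,z)$, where $z=g^*(x_0,y,s)$. At $s=u(x_0)-H(x_0,y)$ it equals $u(x)-H(x,y)$. Integrating from there to $u(x_0)$ gives the first identity in \eqref{eq:FH}, with $a$ the mean of this derivative.

Next, $v(y)=g^*(x,y,g(x,y,v(y)))$. This gives the second identity, with $b$ the mean of $|g^*_s(x,y,s)|$ over $s$ between $g(x,y_0,v(y_0))$ and $g(x,y,v(y))$. The stated properties of $a$ and $b$ follow from A0 and A2.

The identities $g^*_s=1/g_z$, $g^*_x=-g_x/g_z$ and $g^*_y=-g_y/g_z$ give \eqref{eq:DF}. They also give
\[
DF^*_{y_0,y}(x)=|g^*_s(x,y,s)|\,[p_{x,s}(y)-p_{x,s}(y_0)],\qquad s=g(x,y_0,v(y_0)).
\]
The bounds on the lengths follow because $p$ and $q$ are uniformly bi-Lipschitz. When $|x-x_0|$ is below a fixed threshold, the extension of $g$ in A0 lets us write
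\[
q_{y,z}(x)-q_{y,z}(x_0)=\int_0^1Dq_{y,z}(x_0+t(x-x_0))(x-x_0)\,dt.
\]
Equicontinuity of $DF_{x_0,x}/|x-x_0|$ then follows from the uniform continuity of $Dq$ in $(x,y,z)$. Above the threshold it follows from that of $q$. The argument for $F^*$ is the same.
\end{proof}

\subsection*{A3w cannot replace LMP in Theorem \ref{thm:1}}
Let $n\ge2$ and $W=(-1,1)\times(0,1)^{n-1}$. Take $\Omega=W\cup(W+3e_2)$ and $\Omega^*=V=(-2,2)\times(0,1)^{n-1}$. For $\xi\in\overline W$ set
\begin{align*}
g(\xi,y,z)&=\xi\cdot y-z,&u(\xi)&=\tfrac12|\xi|^2+|\xi_1|,\\
g(\xi+3e_2,y,z)&=\xi\cdot y+\chi(y)-z,&u(\xi+3e_2)&=\tfrac12|\xi|^2,
\end{align*}
where $\chi(y)=3n(1-y_1^2)e^{y_2}-\frac12$. Since $|D\chi|\ge3n>\operatorname{diam}W$, condition A1$^*$ holds, and $g$ is a generating function for suitable large intervals. It satisfies A3w because $g_{xx}=0$. The target is $g^*$-convex because $g_x=y$.

Let $v_1$ and $v_2$ be the maxima of $g^*(x,y,u(x))$ over $\overline W$ and $\overline W+3e_2$ respectively. Then
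\[
v_2-v_1=(1-y_1^2)(3ne^{y_2}-\tfrac12)-(|y_1|-1)_+^2,
\]
which has the sign of $1-|y_1|$. Hence $u$ is $g$-convex, with $Yu(\xi+3e_2)=\xi$ and $Yu(\xi)=\xi\pm e_1$ for $\pm\xi_1\ge0$. It solves \eqref{eq:gje} with $\lambda=\Lambda=1$, but it is not $C^1$.

\end{document}
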